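\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Self-similar dynamics in Smoluchowski's coagulation equation with geometric kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the scaling hypothesis for Smoluchowski's coagulation equation with the geometric kernel $(x^{1/3}+y^{1/3})^2$, and more generally with $(x^a+y^a)^2$ for $0<a\le 1/3$. There is exactly one self-similar profile of unit mass, and it attracts every nonzero solution of finite mass. We also classify the solutions that exist for all positive times, find all fat-tailed self-similar solutions, and determine their domains of attraction. The proof is not perturbative. It rests on a growth bound for a weighted Hellinger distance between the Bernstein transforms of two solutions.
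\end{abstract}

\section{Introduction}

In the mean-field theory of binary coalescence, the number density $f(t,x)$ of clusters of size $x>0$ obeys Smoluchowski's equation
\begin{equation}\label{smol}
\partial_t f(t,x)=\frac12\int_0^x K(x-y,y)f(t,x-y)f(t,y)\,dy-f(t,x)\int_0^\infty K(x,y)f(t,y)\,dy\,.
\end{equation}
Suppose that the kernel $K$ is homogeneous of degree $\gamma<1$ and that the mass $m=\int xf\,dx$ is finite. The scaling hypothesis \cite{DE88} predicts that the solution forgets everything about its initial data except $m$, in the sense that
\begin{equation}\label{hyp}
m^{-1}s(t)^2f(t,s(t)x)\longrightarrow F(x)\quad\mbox{as }t\to\infty\,,\qquad s(t)=(mt)^{1/(1-\gamma)}\,,
\end{equation}
with a profile $F$ that depends only on $K$.

For the solvable kernels $2$, $x+y$ and $xy$ there is a complete theory. Menon and Pego found all self-similar solutions and their domains of attraction \cite{MP04}, and the solutions that extend maximally backwards in time are described by a L\'evy--Khintchine formula \cite{Ber02,MP08}. For large classes of other kernels, self-similar profiles are known to exist, with finite mass \cite{EMR05,FL05} and with fat tails \cite{NV13}. Their uniqueness has been shown for kernels close to a constant \cite{NTV16,Thr17} and for $2(xy)^{-\alpha}$ \cite{Lau18}.

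Much less is known about convergence. Lauren\c{c}ot, Niethammer and Vel\'azquez \cite{LNV18} gave the first analysis for a non-solvable kernel, the diagonal one. They showed by an $L^1$ contraction that its solutions typically oscillate, and contrasted this with what is expected of continuous kernels. Ca\~nizo and Throm \cite{CT21} then proved \eqref{hyp} for small bounded perturbations of the constant kernel, which have homogeneity zero.

Here we treat the kernels
\begin{equation}\label{kernel}
K(x,y)=(x^a+y^a)^2\,,\qquad 0<a\le\tfrac13\,,\qquad \gamma=2a\,.
\end{equation}
The main case is $a=1/3$. Then $K$ is the geometric cross-section of two spheres with volumes $x$ and $y$, and so it is their collision rate when the relative speed does not depend on size. Profiles of finite mass for \eqref{kernel} were constructed in \cite{FL05}. We know of no earlier proof of uniqueness or convergence for this kernel. We obtain for \eqref{kernel} both the classification of solutions and the description of domains of attraction that are known for the constant kernel. Our argument does not reach the product kernel $(xy)^a$ or the shear kernel $(x^{1/3}+y^{1/3})^3$.

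The use of Bernstein transforms and the form of our theorems follow \cite{MP04,MP08}. Weighted supremum norms of such transforms were used in \cite{NTV16,CLT21} to compare solutions. The new ingredient is a quadratic distance whose weight depends on the solution. Its time derivative contains a variance, and this variance absorbs the most dangerous contribution of the term $2(xy)^a$ in $K$.

\section{Main results}

\subsection{Reformulation of the problem}

Throughout, $K$ is given by \eqref{kernel}, integrals without limits are over $(0,\infty)$, and $e_q(x):=1-e^{-qx}$.

\begin{definition}\label{D.sol}
A solution is a measurable family $(f_t)_{t>0}$ of nonnegative measures on $(0,\infty)$ such that $M(t):=\int x^\gamma f_t(dx)$ is locally bounded on $(0,\infty)$ and
\begin{equation}\label{weak}
\int\zeta\,df_{t_2}-\int\zeta\,df_{t_1}=\frac12\int_{t_1}^{t_2}\!\!\iint K(x,y)\big[\zeta(x{+}y)-\zeta(x)-\zeta(y)\big]f_t(dx)f_t(dy)\,dt
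\end{equation}
for $0<t_1<t_2$ and $\zeta=e_q$, $q>0$.
\end{definition}

Since $K\min\{x,y,1\}\le4(xy)^\gamma$, approximation by polynomials in $e^{-x}$ extends \eqref{weak} to $\zeta\in C^1_c((0,\infty))$. A finite moment of order $\gamma$ is the usual condition for well-posedness \cite{FL06}. Solutions of the discrete equation are included.

We introduce
\[
\phi(t,q):=\int e_q(x)f_t(dx)\,,\qquad G_b(t,q):=\int x^be_q(x)f_t(dx)\,,\quad b\in\{a,\gamma\}\,,
\]
and the operators
\begin{equation}\label{Tdef}
T_bv(q):=c_b\int\big[v(q)+v(r)-v(q+r)\big]r^{-1-b}\,dr\,,\qquad c_b:=\frac b{\Gamma(1-b)}\,.
\end{equation}
From $e_q+e_r-e_{q+r}=e_qe_r$ and $c_b\int e_r(x)r^{-1-b}dr=x^b$ we get $G_b=T_b\phi$. Thus \eqref{weak} is equivalent to the closed equation
\begin{equation}\label{phieq}
\partial_t\phi=-\phi\,T_\gamma\phi-(T_a\phi)^2\,,
\end{equation}
and we also call $\phi$ a solution. For $\lambda,s>0$, equation \eqref{phieq} is invariant under
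\begin{equation}\label{scaling}
\phi(t,q)\longmapsto\lambda s^\gamma\phi(\lambda t,q/s)\,,\qquad\mbox{that is,}\qquad f_t(dx)\longmapsto\lambda s^\gamma f_{\lambda t}(s\,dx)\,,
\end{equation}
where $f(s\,dx)$ is the image of $f$ under $x\mapsto x/s$. A nonzero solution is \emph{self-similar} if $ts(t)^\gamma f_t(s(t)\,dx)$ is independent of $t$ for some positive function $s$.

Initial data will be taken in the set $\B$ of functions
\begin{equation}\label{LK}
\psi(q)=m_0q+\int e_q(x)\,\nu(dx)\,,\qquad m_0\ge0\,,\quad\nu\ge0\,,\quad\int\min\{x,x^\gamma\}\,\nu(dx)<\infty\,.
\end{equation}
Here $\nu$ is the initial size distribution and $m_0$ is the mass that is initially present as dust, that is, at size zero. Equivalently, $\B$ consists of the Bernstein functions for which
\[
\Lambda_\psi(q):=\int_0^q\psi(r)r^{-1-\gamma}\,dr
\]
is finite for all $q\in(0,\infty)$. Note that $M(t)=c_\gamma\Lambda_{\phi(t)}(\infty)$. The \emph{trace} of a solution is the monotone limit $\psi:=\lim_{t\searrow0}\phi(t,\cdot)$.

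For measures we write $g_n\to g$ if $\int\zeta\,dg_n\to\int\zeta\,dg$ for all continuous $\zeta$ with $|\zeta(x)|\le\min\{x,x^\gamma\}$. By the continuity theorem for Bernstein functions \cite[Chapter~3]{SSV}, this holds exactly when the transforms $\psi_n$ of $g_n$ converge pointwise to that of $g$ and
\begin{equation}\label{tight}
\lim_{q\to0}\limsup_{n\to\infty}\Lambda_{\psi_n}(q)=0\,.
\end{equation}
Indeed, $\Lambda_{\psi_n}(q)$ is comparable to $\int\min\{q^{1-\gamma}x,x^\gamma\}\,g_n(dx)$, so \eqref{tight} expresses the tightness of $x^\gamma g_n$ at infinity. Finally, we set
\begin{equation}\label{dist}
d(\psi_0,\psi_1)^2:=\int\big(\sqrt{\psi_0}-\sqrt{\psi_1}\big)^2\,d\omega\,,\qquad d\omega:=q^{-2-a}\,dq\,,
\end{equation}
and
\[
\kappa:=\frac a{1-\gamma}\in(0,1]\,,\qquad\mu:=0.992\,\kappa\,.
\]

\subsection{Main results}

Our first result is a L\'evy--Khintchine representation of the set of solutions.

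\begin{theorem}\label{thm1}
The trace of every solution belongs to $\B$, and every $\psi\in\B$ is the trace of exactly one solution.
\end{theorem}

For $\rho\in(\gamma,1]$ the trace $q^\rho$ is invariant under \eqref{scaling} when $s=\lambda^{1/(\rho-\gamma)}$. The corresponding solution is therefore self-similar. We denote its value at $t=1$ by $F_\rho$, and the transform of $F_\rho$ by $\Phi_\rho$. By \eqref{twosided} below, $\Phi_\rho(q)\sim q^\rho$ as $q\to0$. Hence $F_1$ has unit mass, while $F_\rho((x,\infty))\sim x^{-\rho}/\Gamma(1-\rho)$ as $x\to\infty$ if $\rho<1$.

\begin{theorem}\label{thm2}
Let $f$ be a nonzero solution with trace $\psi$.
\begin{itemize}
\item[(i)] Let $\psi$ be regularly varying at $0$ with index $\rho\in(\gamma,1]$, and choose $s(t)\to\infty$ with $ts(t)^\gamma\psi(1/s(t))\to1$. Then
\[
ts(t)^\gamma f_t(s(t)\,dx)\to F_\rho\qquad\mbox{as }t\to\infty\,.
\]
\item[(ii)] Conversely, suppose that $ts(t)^\gamma f_t(s(t)\,dx)\to F\ne0$ for some $s(t)\to\infty$. Then $\psi$ is regularly varying at $0$ with an index $\rho\in(\gamma,1]$, and $F=b^\gamma F_\rho(b\,dx)$ for some $b>0$.
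\end{itemize}
\end{theorem}

Data of finite mass $m$ satisfy $\psi(q)\sim mq$. So the scaling hypothesis holds with no further condition on the data.

\begin{corollary}\label{cor1}
Let $f$ be a solution of mass $m\in(0,\infty)$ and let $s(t)=(mt)^{1/(1-\gamma)}$. For every bounded continuous $\zeta$,
\begin{equation}\label{conv}
\lim_{t\to\infty}\frac1m\int\zeta\Big(\frac x{s(t)}\Big)\,x\,f_t(dx)=\int\zeta(x)\,x\,F_1(dx)\,.
\end{equation}
If the initial distribution has a finite second moment, then the transform $\hat\phi_t$ of the rescaled measure $m^{-1}s(t)f_t(s(t)\,dx)$ satisfies $d(\hat\phi_t,\Phi_1)\le Ct^{-\kappa/250}$ for $t\ge1$.
\end{corollary}

We do not expect this exponent to be close to optimal.

\begin{corollary}\label{cor2}
The self-similar solutions are exactly the solutions with trace $cq^\rho$, where $c>0$ and $\rho\in(\gamma,1]$. In particular, $F_1$ is the only self-similar profile of unit mass.
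\end{corollary}

For profiles of finite mass the moment condition in Definition~\ref{D.sol} is automatic. Indeed, the profile equation $\Phi-q\Phi'=(1-\gamma)(\Phi G_\gamma+G_a^2)$ gives $G_\gamma(q)\le1/(1-\gamma)$ for all $q$.

The limit depends only on the behaviour of the kernel for large clusters.

\begin{corollary}\label{cor3}
Let $\tilde K$ be symmetric and measurable, with $C^{-1}K\le\tilde K\le CK$, and assume that $s^{-\gamma}\tilde K(sx,sy)\to K(x,y)$ locally uniformly in $(0,\infty)^2$ as $s\to\infty$. Let $f$ satisfy Definition~\ref{D.sol} with $\tilde K$ in place of $K$ and with $t_1=0$ allowed. If $f_0$ has mass $m\in(0,\infty)$, then \eqref{conv} holds.
\end{corollary}

Section~\ref{S.thm1} contains the proof of Theorem~\ref{thm1}. The idea is to compare two exponents. Solutions with a common trace satisfy $d^2=O(t^\kappa)$ as $t\to0$, by a maximum principle (Lemma~\ref{L.max}). On the other hand $d^2$ cannot grow faster than $t^\mu$ (Lemma~\ref{L.main}), and $\mu<\kappa$. The second fact comes from a lower bound for a dissipation functional, which is valid for every size distribution (Lemmas~\ref{L.variance}--\ref{L.diss}). Theorem~\ref{thm2} and the corollaries are deduced in Section~\ref{S.long}. The elementary numerical inequalities that give $\mu<\kappa$ are proved in Section~\ref{S.const}.

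\section{Proof of Theorem~\ref{thm1}}\label{S.thm1}

We use three properties of $T_b$. First, if $v$ is locally Lipschitz, $\int_0^1|v|r^{-1-b}dr<\infty$, and $v=O(r^\sigma)$ at infinity for some $\sigma<1+b$, then a shift of the variable in \eqref{Tdef} gives
\begin{equation}\label{Tkernel}
T_bv(q)=c_b\int v(r)j_b(q,r)\,dr\quad\mbox{if }v(q)=0\,,\qquad j_b(q,r):=r^{-1-b}-(r-q)^{-1-b}\mathbf 1_{r>q}\,.
\end{equation}
The kernel $j_b$ is positive for $r<q$, and by convexity
\begin{equation}\label{jbound}
-j_b(q,r)\ge(1+b)\,q\,r^{-2-b}\qquad\mbox{for }r>q\,.
\end{equation}
Second,
\begin{equation}\label{symbol}
T_bq^p=\tau_b(p)\,q^{p-b}\,,\qquad\tau_b(p):=\frac{\Gamma(b-p)}{\Gamma(-p)}\,,\qquad b<\re p<1+b\,.
\end{equation}
For $p\in(b,1)$ this is the identity $G_b=T_b\phi$ for the measure $x^{-1-p}dx$, and the general case follows by analytic continuation. Third, for $v\in C_c^\infty((0,\infty))$ and $\tilde v(p):=\int v(q)q^{-1-p}dq$, Mellin inversion and \eqref{symbol} give
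\begin{equation}\label{mellin}
\widetilde{T_bv}(p-b)=\tau_b(p)\,\tilde v(p)\,,\qquad b<\re p<1+b\,.
\end{equation}

The following quantities will appear:
\begin{align*}
A_a&:=-2\inf_{k\in\R}\re\tau_\gamma\Big(\frac{1+3a}2+ik\Big)\,,\qquad
B_a:=2\tau_a(2a)-\frac2{(1+a)\Gamma(1-a)}\,,\\
C_a&:=\frac{c_a}2\int_0^1\theta^{-3/2-a}\big[(1-\theta)^{-a}-(1-\theta)\big]\,d\theta\,,\qquad
W(x,y):=K(x,y)\,\frac{x^\gamma+y^\gamma-(x+y)^\gamma}{(xy)^\gamma}\,.
\end{align*}

\begin{lemma}\label{L.const}
For $0<a\le1/3$ we have $A_a+C_a^2\le1.7\sqrt\kappa$ and $B_a\ge0.9$. Moreover, with $z=(x/y)^a$,
\[
1\le W(x,y)\le4\qquad\mbox{and}\qquad W(x,y)\ge0.81\,\frac{(1+z)^2}{1+z^2}\,.
\]
\end{lemma}

The proof is postponed to Section~\ref{S.const}. We turn to a priori bounds. Recall that every $\psi\in\B$ is nondecreasing and that $\psi(q)/q$ is nonincreasing.

\begin{lemma}\label{L.bounds}
Every $\psi\in\B$ satisfies
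\begin{equation}\label{basic}
q^{-\gamma}\psi\le\Lambda_\psi\,,\qquad0\le T_\gamma\psi\le\Lambda_\psi\,,\qquad0\le T_a\psi\le\sqrt{\psi\,T_\gamma\psi}\,.
\end{equation}
Every solution $\phi$ has a trace $\psi\in\B$, is $C^1$ in $t$, and satisfies
\begin{gather}
0\le-\partial_t\phi\le2\phi\Lambda_\psi\,,\qquad\psi\,e^{-2t\Lambda_\psi}\le\phi(t,\cdot)\le\psi\,,\label{twosided}\\
\Lambda_\psi(q)\le2\Lambda_{\phi(1)}(q)\qquad\mbox{whenever }\Lambda_{\phi(1)}(q)\le1/2\,,\label{backward}\\
-M'=\frac12\iint W(x,y)(xy)^\gamma f_t(dx)f_t(dy)\in\big[\tfrac12M^2,\,2M^2\big]\,,\qquad M(t)\le\frac2t\,.\label{Meq}
\end{gather}
\end{lemma}

\begin{proof}
Since $\psi(r)\ge r\psi(q)/q$ for $r\le q$, we have $q^{-\gamma}\psi\le(1-\gamma)\Lambda_\psi$. Next,
\begin{equation}\label{dominate}
0\le\psi(q)+\psi(r)-\psi(q+r)\le\psi(\min\{q,r\})\,,
\end{equation}
so that $T_\gamma\psi\le c_\gamma(\Lambda_\psi+q^{-\gamma}\psi/\gamma)\le\Lambda_\psi/\Gamma(1-\gamma)\le\Lambda_\psi$. The last bound in \eqref{basic} is the Cauchy--Schwarz inequality for the measure $e_q\nu$.

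For a solution we obtain $0\le-\partial_t\phi\le2\phi\Lambda_{\phi(t)}$. Integration against $r^{-1-\gamma}dr$ over $(0,q)$ yields $-\partial_t\Lambda_{\phi(t)}\le\Lambda_{\phi(t)}^2$. This gives \eqref{backward}. In particular $\psi$ is finite, and as a pointwise limit of Bernstein functions it lies in $\B$. Now \eqref{twosided} follows. By \eqref{dominate} and dominated convergence, the right-hand side of \eqref{phieq} is continuous. To get \eqref{Meq}, integrate \eqref{weak} against $c_\gamma q^{-1-\gamma}dq$ and use $1\le W\le4$.
\end{proof}

By \eqref{twosided}, $\phi(t,q)\sim\psi(q)$ as $q\to0$. So the mass of $f_t$ equals $\psi'(0^+)\in[0,\infty]$ for all $t>0$.

\begin{lemma}\label{L.compact}
Let $\phi_n$ be solutions whose traces $\psi_n$ satisfy \eqref{tight} and converge pointwise to $\psi$. Then a subsequence converges pointwise to a solution with trace $\psi$. Every $\psi\in\B$ is the trace of at least one solution.
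\end{lemma}

\begin{proof}
We have $0\le q\partial_q\phi_n\le\phi_n\le\psi_n$ and $|\partial_t\phi_n|\le2\psi_n\Lambda_{\psi_n}$. So a subsequence converges locally uniformly in $[0,\infty)\times(0,\infty)$ to a function $\phi$ with $\phi(0,\cdot)=\psi$. For $t>0$, $\phi(t,\cdot)$ is a Bernstein function, and $c_\gamma\Lambda_{\phi(t)}(\infty)\le2/t$ by Fatou's lemma. It therefore has neither a constant nor a linear part, and is the transform of a measure with $M(t)\le2/t$. By \eqref{dominate} and \eqref{tight}, $T_b\phi_n(t,q)\to T_b\phi(t,q)$, boundedly in $t$. Hence $\phi$ solves \eqref{phieq}.

Given $\psi$ as in \eqref{LK}, let $\nu_n:=m_0n\delta_{1/n}+\mathbf 1_{[1/n,n]}\nu$. For kernels with $K\le C(1+x+y)$, finite measures of compact support give rise to global weak solutions with $\int(1+x)f_t(dx)$ bounded \cite[Theorem~2.1]{Nor99}. The transforms of $\nu_n$ are bounded by $\psi$ and converge to it, so the first part applies.
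\end{proof}

The next lemma controls the difference of two solutions at those $q$ where little has yet happened.

\begin{lemma}\label{L.max}
Let $\phi^\pm$ be solutions with traces $\psi^\pm$, and put $u:=\phi^+-\phi^-$ and $\psi:=\psi^++\psi^-$. Let $\sigma\in(\gamma,1+a)$, $N\ge0$, and let $q_*\in(0,\infty]$ be such that $\Lambda:=\Lambda_\psi(q_*)<\infty$. Assume that $|\psi^+-\psi^-|\le Nq^\sigma$ for all $q$, and that $|u(t,q)|\le Nq^\sigma$ for $q\ge q_*$ and $t>0$. Then
\[
|u(t,q)|\le Ne^{C\Lambda t}q^\sigma\qquad\mbox{for all }t,q>0\,,
\]
where $C$ depends only on $a$ and $\sigma$.
\end{lemma}

\begin{proof}
With $\phi:=(\phi^++\phi^-)/2$ and $G_b:=T_b\phi$, the difference solves
\begin{equation}\label{ueq}
\partial_tu=-G_\gamma u-\phi\,T_\gamma u-2G_a\,T_au\,.
\end{equation}
For $\eps,\ell>0$ let $w:=e^{\ell t}\big((N+\eps)q^\sigma+\eps\psi\big)$. By \eqref{twosided}, $|u|\le Nq^\sigma+2t\psi\Lambda_\psi$. Hence, on any bounded time interval, $|u|<w$ for all sufficiently small $q$. The same holds at $t=0$ and for $q\ge q_*$. If $q_*=\infty$, it holds for large $q$, because then $|u|\le\psi\le\Lambda q^\gamma$.

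If $|u|<w$ fails somewhere, there is therefore a first time $t>0$ and a point $q<q_*$ with, say, $u(t,q)=w(t,q)$. At this time $0\le w-u\le2w$. Applying \eqref{Tkernel} to $w-u$, and using \eqref{symbol} and $T_b\psi\ge0$, we find
\[
-T_bu(q)\le-T_bw(q)+2c_b\int_0^q\frac{w(r)}{r^{1+b}}\,dr\le Ce^{\ell t}\Big((N+\eps)q^{\sigma-b}+\eps\int_0^q\frac{\psi(r)}{r^{1+b}}\,dr\Big)\,.
\]
By \eqref{basic} we have $\phi\le\psi\le\Lambda q^\gamma$ and $G_a\le\sqrt{\psi\Lambda}\le\Lambda q^a$ at $q$. Also
\[
\Big(\int_0^q\frac{\psi(r)}{r^{1+a}}\,dr\Big)^2\le2\psi(q)\int_0^q\frac{\psi(r)}{r^{1+a}}\int_r^\infty\frac{dr'}{r'^{\,1+a}}\,dr\le\frac2a\,\psi(q)\Lambda\,.
\]
Inserting these bounds in \eqref{ueq} gives $\ell w\le\partial_tu\le C\Lambda w$ at $(t,q)$. This is impossible if $\ell>C\Lambda$. It remains to let $\eps\searrow0$ and $\ell\searrow C\Lambda$.
\end{proof}

We now come to the main estimate. Fix a measure $f\ne0$ with a finite moment of order $\gamma$, and let $\phi$, $G_a$, $G_\gamma$ be its transforms. The mean and the variance of $x^a$ under the probability measure $e_qf/\phi(q)$ are
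\[
R(q):=\frac{G_a(q)}{\phi(q)}\,,\qquad V(q):=\frac{G_\gamma(q)}{\phi(q)}-R(q)^2\,.
\]
These functions are smooth, and
\begin{equation}\label{Rbound}
R(q)^2\le\frac{\max\{1,1/q\}}{\phi(1)}\int x^\gamma f(dx)\,.
\end{equation}
For $v\in C_c^\infty((0,\infty))$ we define the dissipation functional
\[
D_f(v):=\int\big(Vv^2+2\,v\,T_\gamma v+4R\,v\,T_av\big)\,d\omega\,.
\]
Formally, $\frac d{dt}\int v^2\phi^{-1}d\omega=-D_f(v)$ when $v$ solves the linearization of \eqref{phieq}.

\begin{lemma}\label{L.variance}
For $r>0$,
\begin{align*}
0\le R(\theta r)-R(r)&\le\frac{1-\theta}{2\sqrt\theta}\,\sqrt{V(r)}&&\mbox{if }0<\theta<1\,,\\
0\le R(r)-R(\theta r)&\le(1-1/\theta)\,R(r)&&\mbox{if }\theta>1\,.
\end{align*}
\end{lemma}

\begin{proof}
Let $\theta<1$. The function $h:=e_{\theta r}/e_r$ takes values in $[\theta,1]$. It increases with $x$, because $y/(e^y-1)$ is decreasing. Let $\bar h$ be its mean under $e_rf/\phi(r)$. Then
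\[
R(\theta r)-R(r)=\operatorname{Cov}(x^a,h)/\bar h\,.
\]
The covariance of two increasing functions is nonnegative. For the upper bound, combine the Cauchy--Schwarz inequality with the classical estimate
\[
\operatorname{Var}h\le(1-\bar h)(\bar h-\theta)\le\frac{(1-\theta)^2}{4\theta}\,\bar h^2\,.
\]
For $\theta>1$, use $G_a(\theta r)\ge G_a(r)$ and $\phi(\theta r)\le\theta\phi(r)$.
\end{proof}

\begin{lemma}\label{L.product}
For $v\in C_c^\infty((0,\infty))$,
\[
4\int R\,v\,T_av\,d\omega\ge\int\big(B_aR-2C_a\sqrt V\big)\,q^{-a}v^2\,d\omega\,.
\]
\end{lemma}

\begin{proof}
Write $v=qU$ and $w:=qU^2$. As $T_a$ annihilates linear functions, \eqref{Tkernel} gives
\[
T_av(q)=c_a\int\big(U(r)-U(q)\big)\,r\,j_a(q,r)\,dr\,,
\]
and the same formula holds for $w$ with $U^2$ in place of $U$. Consequently
\[
2\int R\,v\,T_av\,d\omega=\int q^{-1-a}R\,T_aw\,dq-c_a\iint q^{-1-a}R(q)\,r\,j_a(q,r)\big(U(r)-U(q)\big)^2\,dr\,dq\,.
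\]
Here and below the double integrals converge absolutely, by \eqref{Rbound} and $a<1/2$.

We group the points $(q,r)$ and $(r,q)$, where $q<r$. By \eqref{jbound} and the monotonicity of $R$,
\[
-q^{-1-a}R(q)\,r\,j_a(q,r)-r^{-1-a}R(r)\,q\,j_a(r,q)\ge q^{-a}r^{-1-a}\big[(1+a)R(q)-R(r)\big]\ge0\,.
\]
This step dictates the exponent in $d\omega$. It shows that the double integral contributes a nonnegative amount.

For the remaining term, \eqref{Tkernel} gives
\[
R(q)\,T_aw(q)=T_a(Rw)(q)+c_a\int\big(R(q)-R(r)\big)w(r)j_a(q,r)\,dr\,.
\]
We integrate against $q^{-1-a}dq$, use \eqref{mellin} with $p=2a$, and substitute $q=\theta r$. The result is $\int w(r)r^{-1-2a}Z(r)\,dr=\int Zq^{-a}v^2\,d\omega$, where
\begin{align*}
Z(r)=\tau_a(2a)R(r)&-c_a\int_0^1\theta^{-1-a}\big[(1-\theta)^{-1-a}-1\big]\big(R(\theta r)-R(r)\big)\,d\theta\\
&-c_a\int_1^\infty\theta^{-1-a}\big(R(r)-R(\theta r)\big)\,d\theta\,.
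\end{align*}
Lemma~\ref{L.variance} yields $Z\ge\frac12B_aR-C_a\sqrt V$.
\end{proof}

\begin{lemma}\label{L.diss}
Let $H_f(q):=1.7\sqrt\kappa\,q^{-2a}\phi(q)-0.9\,q^{-a}G_a(q)$, which is linear in $f$. Then
\begin{equation}\label{Dlower}
D_f(v)\ge-\int H_f\,\frac{v^2}\phi\,d\omega\qquad\mbox{for }v\in C_c^\infty((0,\infty))\,.
\end{equation}
If $(f_t)$ is a nonzero solution, then for almost every $t$
\begin{equation}\label{Hupper}
\sup_{q>0}H_{f_t}(q)\le-\mu\,\frac{M'(t)}{M(t)}\,.
\end{equation}
\end{lemma}

\begin{proof}
Plancherel's theorem and \eqref{mellin} on the line $\re p=(1+3a)/2$ give
\[
2\int v\,T_\gamma v\,d\omega\ge-A_a\int q^{-2a}v^2\,d\omega\,.
\]
We add the bound of Lemma~\ref{L.product} and use $V-2C_aq^{-a}\sqrt V\ge-C_a^2q^{-2a}$. This leads to
\[
D_f(v)\ge-\int\big[(A_a+C_a^2)q^{-2a}-B_aq^{-a}R\big]v^2\,d\omega\,,
\]
and \eqref{Dlower} follows from Lemma~\ref{L.const}.

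Since $3a\le1$, we have $e_q(x)\le(qx)^{3a}$. Therefore
\[
H_f(q)\le\int g\big((qx)^a\big)\,x^\gamma f(dx)\,,\qquad g(\xi):=\big(1.7\sqrt\kappa\,\xi-0.9\,\xi^2\big)_+\,.
\]
Maximizing a quadratic polynomial in $\xi$ shows that
\[
g(\xi)+g(z\xi)\le\frac{2.89\,\kappa}{3.6}\,\frac{(1+z)^2}{1+z^2}\qquad\mbox{for }\xi,z>0\,.
\]
This also covers the case where one of the two terms vanishes, because the last fraction is at least one. Now $2.89/(3.6\cdot0.81)<0.992$, so Lemma~\ref{L.const} gives $g((qx)^a)+g((qy)^a)\le\mu W(x,y)$. We integrate against $\frac12(xy)^\gamma f_t(dx)f_t(dy)$ and obtain $MH_{f_t}\le-\mu M'$ from \eqref{Meq}.
\end{proof}

Lemma~\ref{L.diss} concerns infinitesimal perturbations. To compare two distant solutions we join them by a chain of nearby ones. We fix the exponents
\[
\sigma_-:=\tfrac14+\tfrac32a\,,\qquad\sigma_+:=1+\tfrac34a\,,\qquad\mbox{so that}\quad\gamma<\sigma_-<1<\sigma_+<1+a\,.
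\]

\begin{lemma}\label{L.main}
Let $\phi_0,\phi_1$ be solutions with nonzero traces $\psi_0,\psi_1$. Assume that $c_\gamma\Lambda_{\psi_j}(\infty)\le M_*<\infty$ for $j=0,1$, and that $\psi_0-\psi_1=O(q^{\sigma_+})$ as $q\to0$. Then
\[
d\big(\phi_0(t),\phi_1(t)\big)\le\pi\,(1+2M_*t)^{\mu/2}\,d(\psi_0,\psi_1)\qquad\mbox{for all }t>0\,.
\]
\end{lemma}

\begin{proof}
We work on a fixed bounded time interval. Constants may depend on this interval and on $\psi_0,\psi_1$, but not on the parameters $i,n,L$ below.

\emph{Step 1: The chain.} For $\theta\in(0,1)$ let $\phi_\theta$ be a solution with trace $\psi_\theta:=(1-\theta)\psi_0+\theta\psi_1$. For integers $0\le i<n$ put
\[
\phi^-:=\phi_{i/n}\,,\qquad\phi^+:=\phi_{(i+1)/n}\,,\qquad u:=\phi^+-\phi^-\,,\qquad\phi:=\tfrac12(\phi^++\phi^-)\,.
\]
Let $f$ be the measure with transform $\phi$, and let $G_b$ and $R$ refer to $f$. Since $\psi_j\le Cq^\gamma$, Lemma~\ref{L.max} applies with $q_*=\infty$ and $\sigma=\sigma_\pm$. Together with \eqref{twosided} and \eqref{Rbound} it gives
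\begin{equation}\label{chain}
|u|\le\frac Cn\min\{q^{\sigma_-},q^{\sigma_+}\}\,,\qquad\phi\ge\frac1C\min\{q,1\}\,,\qquad R\le C\max\{1,q^{-1/2}\}\,.
\end{equation}
In view of \eqref{dominate} we also have
\[
|T_bu(q)|\le c_b\int\min\Big\{\frac{C(q+r)}n,\ (\psi_0+\psi_1)(\min\{q,r\})\Big\}\,\frac{dr}{r^{1+b}}\,.
\]
So $T_bu\to0$ as $n\to\infty$, uniformly in $i$, in $t$ and for bounded $q$.

\emph{Step 2: One link.} Choose $\chi_*\in C_c^\infty(\R)$ with $0\le\chi_*\le1$ and $\chi_*(0)=1$. For $L\ge1$ let $\chi(q):=\chi_*(L^{-1}\ln q)$ and
\[
E_i(t):=\int\frac{(\chi u)^2}\phi\,d\omega\,.
\]
The mean satisfies $-\partial_t\phi=\phi G_\gamma+G_a^2+\frac14\big(uT_\gamma u+(T_au)^2\big)$. With \eqref{ueq} this gives
\begin{equation}\label{Eeq}
E_i'=-D_f(\chi u)+\int\frac{(\chi u)^2}\phi\,\frac{uT_\gamma u+(T_au)^2}{4\phi}\,d\omega+\int\chi u\,(2S_\gamma+4RS_a)\,d\omega\,,
\end{equation}
where, by \eqref{Tkernel},
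\[
S_b(q):=T_b(\chi u)(q)-\chi(q)T_bu(q)=c_b\int\big(\chi(r)-\chi(q)\big)u(r)j_b(q,r)\,dr\,.
\]

By Step 1, the second term in \eqref{Eeq} is at most $\eps_nE_i$, where $\eps_n$ does not depend on $i$ and tends to $0$ as $n\to\infty$ for fixed $L$.

For the third term, note that $|\chi(r)-\chi(q)|\le CL^{-1}|\ln(r/q)|$, and that $\int|\ln r|\,r^\sigma|j_b(1,r)|\,dr$ is finite for $b<\sigma<1+b$. Hence
\[
|S_b|\le\frac C{nL}\,q^{-b}\min\{q^{\sigma_-},q^{\sigma_+}\}\,.
\]
By \eqref{chain}, the third term is then bounded by
\[
\frac C{n^2L}\Big(\int_0^1\big(q^{-3a/2}+q^{-(1+a)/2}\big)\,dq+\int_1^\infty q^{a-3/2}\,dq\Big)\le\frac C{n^2L}\,.
\]

To the first term we apply Lemma~\ref{L.diss}, using that $H_f$ is linear in $f$. If $M^\pm$ are the moments of order $\gamma$ that belong to $\phi^\pm$, we arrive at
\[
E_i'\le\Big(\eps_n-\frac\mu2\,\frac d{dt}\ln(M^+M^-)\Big)E_i+\frac C{n^2L}\,.
\]
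By \eqref{Meq}, $M^\pm(0)/M^\pm(t)\le1+2M_*t$. Gronwall's lemma gives
\begin{equation}\label{link}
\sqrt{E_i(t)}\le e^{\eps_nt}(1+2M_*t)^{\mu/2}\Big(\sqrt{E_i(0)}+\frac C{n\sqrt L}\Big)\,.
\end{equation}

\emph{Step 3: Summation.} The Cauchy--Schwarz inequality gives $(\sqrt{\psi_0}+\sqrt{\psi_1})^2\le\psi_\theta/(\theta(1-\theta))$. With $\theta_i:=(i+\frac12)/n$, and by convexity of $(\theta(1-\theta))^{-1/2}$,
\[
\sum_i\sqrt{E_i(0)}\le\frac{d(\psi_0,\psi_1)}n\sum_i\frac1{\sqrt{\theta_i(1-\theta_i)}}\le\pi\,d(\psi_0,\psi_1)\,.
\]
On the other hand $(\sqrt{\phi^+}-\sqrt{\phi^-})^2\le u^2/\phi$, so that
\[
\big\|\chi\big(\sqrt{\phi_1(t)}-\sqrt{\phi_0(t)}\big)\big\|_{L^2(\omega)}\le\sum_i\sqrt{E_i(t)}\,.
\]
We sum \eqref{link} over $i$, let $n\to\infty$, and then let $L\to\infty$ using Fatou's lemma.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm1}]
By Lemmas~\ref{L.bounds} and~\ref{L.compact}, only uniqueness remains. Let $\phi_0,\phi_1$ be solutions with the same trace $\psi$. If $\Lambda_\psi(\infty)<\infty$, they coincide by Lemma~\ref{L.max} with $N=0$ and $q_*=\infty$.

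Otherwise, for small $t_0>0$, define $q_*\ge1$ by $t_0\Lambda_\psi(q_*)=1$. Since $\Lambda_\psi(q)\le Cq^{1-\gamma}$ for $q\ge1$, and by \eqref{basic},
\[
q_*^{-1}\le Ct_0^{1/(1-\gamma)}\,,\qquad\psi(q_*)\le q_*^\gamma/t_0\,.
\]
Here and below $C$ is independent of $t_0$. For $q\ge q_*$ we have $0\le\phi_j\le\psi(q_*)q/q_*$. So Lemma~\ref{L.max} applies with $\sigma=\sigma_+$ and $N=\psi(q_*)q_*^{-\sigma_+}$, and yields
\[
|\phi_0-\phi_1|(t_0,q)\le C\psi(q_*)(q/q_*)^{\sigma_+}\,.
\]
For $q\le q_*$, \eqref{twosided} gives $\phi_j(t_0,q)\ge e^{-2}\psi(q_*)q/q_*$. Therefore
\begin{align*}
d\big(\phi_0(t_0),\phi_1(t_0)\big)^2&\le C\psi(q_*)\Big(\int_0^{q_*}\Big(\frac q{q_*}\Big)^{1+3a/2}d\omega+\int_{q_*}^\infty\frac q{q_*}\,d\omega\Big)\\
&\le C\psi(q_*)\,q_*^{-1-a}\le Ct_0^{-1}q_*^{a-1}\le Ct_0^\kappa\,.
\end{align*}
We apply Lemma~\ref{L.main} starting from time $t_0$, with $M_*=2/t_0$. For $t>t_0$ we obtain
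\[
d\big(\phi_0(t),\phi_1(t)\big)^2\le C\,(4t/t_0)^\mu\,t_0^\kappa\,.
\]
As $\mu<\kappa$, the right-hand side tends to $0$ with $t_0$.
\end{proof}

\section{Long-time behaviour}\label{S.long}

\begin{proof}[Proof of Corollary~\ref{cor2}]
The solutions with trace $cq^\rho$ are self-similar by Theorem~\ref{thm1}. Conversely, let $\phi(t,q)=t^{-1}s(t)^{-\gamma}\Phi(s(t)q)$ be a nonzero solution, where we may assume $s(1)=1$. By \eqref{twosided}, $\phi(t,q)/\phi(1,q)\to1$ as $q\to0$. This means that
\[
\lim_{q\to0}\frac{\Phi(s(t)q)}{\Phi(q)}=t\,s(t)^\gamma\qquad\mbox{for all }t>0\,.
\]
In particular $s$ is injective. The numbers $b>0$ for which $\Phi(bq)/\Phi(q)$ has a positive finite limit thus form an uncountable, and hence dense, multiplicative group. Since $\Phi$ is monotone, it is regularly varying at $0$ \cite[Section~VIII.8]{Fel}. Its index $\rho$ lies in $[\gamma,1]$, because $\Phi(1)q\le\Phi(q)\le Cq^\gamma$ for $q\le1$.

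It follows that $s(t)^{\rho-\gamma}=t$, and so $\rho>\gamma$. Hence $\phi$ is invariant under \eqref{scaling} with $s=\lambda^{1/(\rho-\gamma)}$. The same is true of its trace, which must be $cq^\rho$. The mass equals one only if $\rho=c=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Consider the solutions $\phi_\lambda(t,q):=\lambda s(\lambda)^\gamma\phi(\lambda t,q/s(\lambda))$. Their traces satisfy
\begin{equation}\label{resc}
\psi_\lambda(q)=\lambda s(\lambda)^\gamma\psi(q/s(\lambda))\,,\qquad\Lambda_{\psi_\lambda}(q)=\lambda\,\Lambda_\psi(q/s(\lambda))\,.
\end{equation}

(i) As $\lambda\to\infty$ we have $\psi_\lambda(q)\to q^\rho$, and Karamata's theorem gives $\Lambda_{\psi_\lambda}(q)\to q^{\rho-\gamma}/(\rho-\gamma)$. By Lemma~\ref{L.compact} and Theorem~\ref{thm1}, $\phi_\lambda(1,\cdot)\to\Phi_\rho$. Condition \eqref{tight} carries over from $\psi_\lambda$ to $\phi_\lambda(1,\cdot)\le\psi_\lambda$, which proves the claim.

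(ii) By assumption, $\phi_\lambda(1,\cdot)$ satisfies \eqref{tight} and converges to the transform $\Phi\ne0$ of $F$. By \eqref{backward}, the traces $\psi_\lambda$ satisfy \eqref{tight} as well, and so they are locally bounded for large $\lambda$. Any sequence $\lambda\to\infty$ therefore has a subsequence along which $\psi_\lambda\to\psi_*$ and $\phi_\lambda\to\phi_*$. Here $\phi_*$ is a solution with trace $\psi_*$, and $\phi_*(1,\cdot)=\Phi$. By \eqref{twosided}, $\phi_*>0$ everywhere.

Fix $t>0$ and put $b_\lambda:=s(\lambda t)/s(\lambda)$. Then
\[
\phi_{\lambda t}(1,q)=t\,b_\lambda^\gamma\,\phi_\lambda(t,q/b_\lambda)\,,\qquad\Lambda_{\phi_{\lambda t}(1)}(q)=t\,\Lambda_{\phi_\lambda(t)}(q/b_\lambda)\,.
\]
Both $\phi_{\lambda t}(1,\cdot)$ and $\phi_\lambda(t,\cdot)$ satisfy \eqref{tight} and have positive limits. The second identity thus keeps $b_\lambda$ away from $0$ and $\infty$. If $b$ is a limit point, the first identity gives $\Phi(q)=tb^\gamma\phi_*(t,q/b)$. Hence $\phi_*$ is self-similar, and $\psi_*=cq^\rho$ by Corollary~\ref{cor2}. This identifies $F$.

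The constants $c$ and $\rho$ are determined by $\Phi(q)\sim cq^\rho$, so the whole family $\psi_\lambda$ converges. By \eqref{resc},
\[
n\,\Lambda_\psi(q/s(n))\to\frac{c\,q^{\rho-\gamma}}{\rho-\gamma}\qquad\mbox{as }n\to\infty\,.
\]
Since $\Lambda_\psi$ is monotone, this implies that it is regularly varying at $0$ with index $\rho-\gamma>0$ \cite[Section~VIII.8]{Fel}. Its derivative $q^{-1-\gamma}\psi(q)$ is monotone. By the monotone density theorem, $\psi$ is regularly varying with index $\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Theorem~\ref{thm2}(i) applies with $\rho=1$ and $ts^\gamma=s/m$. The mass distributions in \eqref{conv} are probability measures that converge vaguely to a probability measure. Hence they converge weakly.

Assume now that the second moment of the data is finite, and let $\bar\phi$ be the solution with trace $mq$. By \eqref{twosided}, both $\phi(1,q)$ and $\bar\phi(1,q)$ equal $mq+O(q^{2-\gamma})$ as $q\to0$, and $2-\gamma>\sigma_+$. So their distance is finite, and Lemma~\ref{L.main} gives $d(\phi(t),\bar\phi(t))^2\le Ct^\mu$ for $t\ge1$. By \eqref{dist}, the rescaling multiplies $d^2$ by $m^{-1}s(t)^{-a}=Ct^{-\kappa}$. Finally, $(\kappa-\mu)/2=\kappa/250$.
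\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
Define $\phi_\lambda$ as above, with $s(\lambda)=(m\lambda)^{1/(1-\gamma)}$. The corresponding measures $f^\lambda_t$ solve \eqref{weak} with the kernel $K_\lambda(x,y):=s^{-\gamma}\tilde K(sx,sy)$. Moreover $\phi_\lambda\le\psi_\lambda\le q$ and $\psi_\lambda\to q$. As $K_\lambda$ is comparable to $K$, the proof of Lemma~\ref{L.bounds} gives $|\partial_t\phi_\lambda|\le Cq^{2-\gamma}$ and $\int x^\gamma f^\lambda_t(dx)\le C/t$. Together with the bound on the mass, this shows that for fixed $t,q>0$ and $\eps<1$
\[
\int_{x\notin[\eps,1/\eps]}(1+x^\gamma)\,e_q(x)\,f_t^\lambda(dx)\le C(t,q)\,\eps^{1-\gamma}\,.
\]
We have $|K_\lambda-K|\le C(x^\gamma+y^\gamma)$, and $K_\lambda\to K$ uniformly on $[\eps,1/\eps]^2$. Hence
\[
\iint|K_\lambda-K|\,e_q(x)e_q(y)\,f^\lambda_t(dx)f^\lambda_t(dy)\to0\,,
\]
and this integral is bounded by $Cq^{2-\gamma}$. So $\phi_\lambda$ solves \eqref{phieq} up to an error that vanishes in the limit. As in Lemma~\ref{L.compact}, the family is precompact and each limit point is a solution with trace $q$. Theorem~\ref{thm1} gives $\phi_\lambda(1,\cdot)\to\Phi_1$, and \eqref{conv} follows as before.
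\end{proof}

\section{Estimates for the constants}\label{S.const}

We use the following tabulated values:
\[
1.354<\Gamma(2/3)<1.355\,,\qquad\Gamma(1/6)<5.567\,,\qquad\Gamma(5/6)>1.128\,,\qquad\min_{(0,\infty)}\Gamma>0.885\,.
\]

\begin{proof}[Proof of Lemma~\ref{L.const}]
\emph{Step 1: The constant $A_a$.} Put $p:=(1+3a)/2$, $\alpha:=1+\gamma-p=(1+a)/2$ and $\beta:=p-\gamma=(1-a)/2$. From \eqref{symbol},
\[
2\tau_\gamma(p)=\frac{1-9a^2}{1-a}\,\frac{\Gamma(\alpha)}{\Gamma(2-p)}\ge1.35\,\frac{1-3a}{1-2a}=1.35\,(1-\kappa)\,.
\]
Here we used $\Gamma(\alpha)\ge\Gamma(2/3)$, $\Gamma(2-p)\le1$ and $(1+3a)(1-2a)\ge1-a$.

Next we apply \eqref{Tkernel} at $q=1$ to $v(r)=r^p(1-\cos(k\ln r))$. By \eqref{jbound},
\[
\tau_\gamma(p)-\re\tau_\gamma(p+ik)\le c_\gamma\int(1-\cos k\eta)\big(e^{-\beta\eta}-(1+\gamma)e^{-\alpha\eta}\big)\,d\eta=:c_\gamma J\,.
\]
With $X:=\sqrt{(1+\gamma)\alpha}$ and $Y:=\sqrt\beta$, the integral equals
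\[
J=\frac{4a^2}{1-a^2}+\frac{X^2}{\alpha^2+k^2}-\frac{Y^2}{\beta^2+k^2}\le\frac32a+\frac{(X-Y)^2}{\alpha^2-\beta^2}=\frac32a+a\Big(\frac{2+a}{X+Y}\Big)^2\,.
\]
We used the Cauchy--Schwarz inequality, $\alpha^2-\beta^2=a$, and $X^2-Y^2=a(2+a)$. The sum $X+Y$ is concave in $a$, so the last square is largest at an endpoint of $[0,1/3]$. Its values there are $2$ and $49/(13+2\sqrt{30})<2.05$. Hence $J\le3.55\,a$, and
\[
2c_\gamma J\le3.55\,\frac{\gamma^2(1-\gamma)}{\Gamma(2-\gamma)}\le\frac{3.55\cdot4}{27\cdot0.885}<0.595\,.
\]
Altogether,
\begin{equation}\label{Abound}
A_a\le0.595-1.35\,(1-\kappa)\,.
\end{equation}

\emph{Step 2: The constant $C_a$.} The integral in the definition of $C_a$ increases with $a$. So does $c_a$, because $\frac d{da}\ln c_a\ge3+(\Gamma'/\Gamma)(1/2)>0$. For $a=1/3$, analytic continuation of Euler's Beta integral evaluates the integral as
\[
\mathrm B\big({-\tfrac56},\tfrac23\big)-\mathrm B\big({-\tfrac56},2\big)=\frac{\Gamma(1/6)\Gamma(2/3)}{5\,\Gamma(5/6)}+\frac{36}5<8.6\,.
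\]
Since $c_a\le a\le\kappa$, we get $C_a\le4.3\,\kappa$. We also get
\[
C_a\le C_{1/3}=\frac{\Gamma(1/6)}{30\,\Gamma(5/6)}+\frac6{5\,\Gamma(2/3)}<1.051\,,\qquad\mbox{so}\quad C_a^2<1.105\,.
\]
If $\kappa\le1/10$, then \eqref{Abound} gives $A_a+C_a^2\le0.595-1.215+0.185<0$. If $\kappa\ge1/10$, it gives
\[
A_a+C_a^2\le0.35+1.35\,\kappa=1.7\sqrt\kappa-(1-\sqrt\kappa)(1.35\sqrt\kappa-0.35)\le1.7\sqrt\kappa\,.
\]

\emph{Step 3: The constant $B_a$.} By \eqref{symbol} and Euler's product formula,
\[
B_a=\frac2{\Gamma(1-a)}\Big(2\Pi-\frac1{1+a}\Big)\,,\qquad\Pi:=\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\prod_{n\ge1}\Big(1-\frac{a^2}{(n-a)^2}\Big)\,.
\]
We have $\sum_{n\ge2}(n-\frac13)^{-2}\le\frac9{25}+\frac6{13}<\frac56$, and so $\Pi\ge(1-\frac94a^2)(1-\frac56a^2)$. The function $2(1-\frac94a^2)(1-\frac56a^2)-\frac1{1+a}$ is concave on $[0,1/3]$, with values $1$ and $\frac{11}{18}$ at the endpoints. Therefore $B_a\ge11/(9\cdot1.355)>0.9$.

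\emph{Step 4: The function $W$.} The claims are symmetric in $x$ and $y$, so let $z\le1$. Then
\[
W=(1+z)^2\delta\,,\qquad\delta:=1-\frac{(1+z^{1/a})^{2a}-1}{z^2}\le1\,,
\]
and $W\le4$. Since $1/a\ge3$, we have $(1+z^{1/a})^{2a}\le(1+z^3)^{2/3}$. By Taylor's formula with integral remainder, $\big(1+\frac23\xi-(1+\xi)^{2/3}\big)/\xi^2$ decreases in $\xi>0$. Its value at $\xi=1$ exceeds $0.079$. Thus
\[
\delta\ge1-\tfrac23z+0.079\,z^4\,.
\]
In particular $W\ge(1+2z)(1-\frac23z)\ge1$. With $\eta:=z-\frac12$ we also find
\[
(1+z^2)\,\delta\ge\tfrac56-\tfrac16\eta-\tfrac23\eta^3+0.079\,(z^4+z^6)\,.
\]
For $\eta\le0$ this is at least $\frac56$. For $\eta\ge0$ we insert
\[
z^4+z^6\ge\tfrac5{64}+\tfrac{11}{16}\eta+\tfrac{39}{16}\eta^2+\tfrac92\eta^3+\tfrac{19}4\eta^4
\]
and obtain
\begin{align*}
(1+z^2)\,\delta&\ge0.839-0.113\,\eta+\eta^2\big(0.192-0.312\,\eta+0.375\,\eta^2\big)\\
&\ge0.839-0.113\,\eta+\tfrac18\eta^2\ge0.839-2\,(0.113)^2>0.81\,.\qedhere
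\end{align*}
\end{proof}

\end{document}
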